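\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\tF}{\widetilde F}
\newcommand{\sfb}{\mathsf b}
\newcommand{\vt}{\vartheta}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hgt}{\operatorname{ht}}
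\newcommand{\ini}{\operatorname{in}}
\newcommand{\Upol}{U^{\mathrm{pol}}}

\begin{document}

\title[Root vectors for quantum symmetric Kac--Moody pairs]{Root vectors and Drinfeld's second realization for quantum symmetric Kac--Moody pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B37; 17B67; 81R50}
\keywords{Quantum symmetric pairs, $q$-Onsager algebra, root vectors, Drinfeld realization}

\begin{abstract}
We construct real and imaginary root vectors for the coideal subalgebra $\cB$ of every quantum symmetric pair of symmetrizable Kac--Moody type. They generate one subalgebra for each ray of restricted roots, and $\cB$ is the ordered tensor product of these subalgebras. Each factor is a coideal subalgebra of the same kind as $\cB$ in a quantized Levi subalgebra. In affine type, quasi-split or not, we obtain a second realization of $\cB$ by currents and a presentation of Drinfeld type. The starting point is the work of P.~Baseilhac and S.~Kolb on the $q$-Onsager algebra. All proofs are independent of the type.
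\end{abstract}

\maketitle

\section{Introduction}
Quantum symmetric pairs were introduced by G.~Letzter \cite{Le99} for semisimple Lie algebras and by S.~Kolb \cite{Ko14} for symmetrizable Kac--Moody algebras $\g$. Such a pair is attached to a Satake diagram $(X,\tau)$ and consists of the quantized enveloping algebra $U$ of $\g$ and a coideal subalgebra $\cB$. It is called quasi-split if $X=\emptyset$, and split if in addition $\tau=\id$. The split pair for $\widehat{\mathfrak{sl}}_2$ gives the $q$-Onsager algebra. For this algebra P.~Baseilhac and Kolb \cite{BK20} found root vectors, a PBW basis and $q$-analogs of Onsager's relations. Their real root vectors come from a braid group action. Their imaginary root vectors are defined by a quadratic formula with carefully chosen terms of lower order, and a long induction shows that they commute.

That work became the rank one input for analogs of Drinfeld's second realization. M.~Lu and W.~Wang treated the split pairs of affine type ADE \cite{LW21}, and W.~Zhang the other untwisted split pairs \cite{Zh22}. Together they treated quasi-split pairs of affine type ADE for which $\tau$ fixes the affine node, see \cite{LWZ23,LWZ24}. These presentations underlie the theory of boundary $q$-characters \cite{Pr23,LP25} and recent work on $K$-matrices \cite{ALPV26}. In finite type, root vectors exist for all Satake diagrams \cite{WZ23,LYZ24}.

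Two large classes of pairs have remained out of reach. For affine pairs with $X\neq\emptyset$ the imaginary root vectors belong to a noncommutative subalgebra, and no analog of the formula in \cite{BK20} is known. In indefinite type there are infinitely many imaginary rays, and the braid group produces none of them. The problem is not to find some basis, since any lift of a PBW basis of the positive part $U^+$ will do \cite[Proposition 6.2]{Ko14}. The problem is to find lifts which multiply as root vectors should.

In this paper we solve this problem for all Satake diagrams. The algebra $\cB$ is generated by a Hopf subalgebra $H$ and by elements $B_i=E_i+\vt(E_i)$, where $\vt$ is an automorphism of $U$. Let $\Qb$ be the restricted root lattice and $\hgt$ its height function. The algebra $U$ is $\Qb$-graded, but $\cB$ is not. For a linear form $\ell:\Qb\to\R$ define
\begin{align}\label{eq:Bell}
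 \cB_\ell=\{a\in\cB\,|\,\ell(\mu)\le 0 \text{ for all weights $\mu$ occurring in $a$}\}.
\end{align}
This is obviously a subalgebra, and we call it a \emph{root subalgebra}. Our main point is that $\cB_\ell$ is as large as it can possibly be. Call $\ell(\alpha)/\hgt(\alpha)$ the slope of a root $\alpha$ of positive height. For generic $\ell$ two such roots have the same slope exactly if their restrictions are proportional.

\medskip
\noindent{\bf Theorem I.} (Theorem \ref{thm:PBW}) \textit{The algebra $\cB$ is the ordered tensor product over $H$ of the subalgebras $\cB(s)=\cB_{\ell-s\hgt}$ for $s\in\R$. There are root vectors in $\cB$, indexed by the roots of positive height counted with multiplicity, whose ordered monomials form an $H$-basis of $\cB$ for any total ordering. The ordered monomials in the root vectors of slope $s$ form an $H$-basis of $\cB(s)$.}
\medskip

Proposition \ref{prop:product} expresses products of basis elements in terms of the structure of $U^+$. The second theorem describes the root subalgebras and their position inside $\cB$. The form $\ell$ determines a Levi subalgebra $\cL$ and a nilradical $\cN$ in $U$, see Section \ref{sec:parabolic}. The algebra $\cL$ is a Hopf algebra, and its positive part is generated by skew primitive elements. Let $\Upsilon$ denote the quasi $K$-matrix of the pair.

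\medskip
\noindent{\bf Theorem II.} (Theorems \ref{thm:Levi}, \ref{thm:graded}, \ref{thm:second}) \textit{For every $\ell$ the following hold.
\begin{enumerate}
\item The algebra $\cB_\ell$ is isomorphic to a coideal subalgebra $\cB^\circ_\ell$ of $\cL$. This subalgebra is generated by $H$ and by elements $e+\vt(e)+\lambda_eK_\alpha$, where $e$ is skew primitive of weight $\alpha$ and $\lambda_e$ is a scalar.
\item The form $\ell$ filters $\cB$, with associated graded algebra $\cN\rtimes\cB_\ell^\circ$.
\item There is a factorization $\Upsilon=\Upsilon_-\Upsilon_0\Upsilon_+$ with $\Upsilon_0$ in the completion of $\cL$. The map $\Xi(a)=\Upsilon_-^{-1}a\Upsilon_-$ sends an element of degree $n$ with leading term $z$ to $z+\dots+\kappa(z)$. Here $\kappa(z)=\Upsilon_0\vt^{-1}(z)\Upsilon_0^{-1}$, and the omitted terms have degrees strictly between $-n$ and $n$. For $n=0$ one has $\Xi(a)=z=\kappa(z)$.
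\end{enumerate}}
\medskip

Now let $\g$ be affine with minimal imaginary root $\delta$. If $\ell(\delta)=0$, then $\cN$ is a parabolic analog of one half of Drinfeld's second realization. We show that for a suitable normalization of $\ell$ it is generated by its component $V$ of degree one, which is spanned by the modes of finitely many currents.

\medskip
\noindent{\bf Theorem III.} (Theorem \ref{thm:Drinfeld}) \textit{For any affine Satake diagram and any such $\ell$, the algebra $\cB$ is generated by $\cB_\ell$ and by elements $\beta(v)$ for $v\in V$, and
\[ \Xi(\cB_\ell)=\cB_\ell^\circ,\qquad \Xi(\beta(v))=v+\kappa(v). \]
A complete set of relations consists of the undeformed relations of the smash product $T(V)\rtimes\cB_\ell^\circ$ and of the defining relations of $\cN$, with correction terms determined by $\kappa$.}
\medskip

If $\ell$ vanishes on no real root then $\cB_\ell$ is commutative, see Corollary \ref{cor:commute}. For the $q$-Onsager algebra it is generated by the imaginary root vectors of \cite{BK20}, and Example \ref{ex:Onsager} explains their terms of lower order. Corollary \ref{cor:coproduct} gives, in all types, the triangularity of the coproduct on which boundary $q$-characters are based.

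We stress two limits of Theorem III. First, it is a presentation relative to $\cN$ and $\cB^\circ_\ell$, and we do not spell it out in scalar relations type by type. Second, the correction terms are given by a closed formula for relations of degree at most three, but only by a finite recursion in higher degrees.

Everything rests on Theorem \ref{thm:degree}, which determines the convex hull of the weights of a canonical lift $\sfb(x)\in\cB$ of $x\in U^+$. The lift is the inverse of the Letzter map of Kolb and M.~Yakimov \cite{KY21,KY26}. Proposition \ref{prop:product} is a form of their star product, and Lemma \ref{lem:Upsilon} is a version of their formula for the quasi $K$-matrix. The material of Section \ref{sec:parabolic} is in essence known. It adapts the Harder--Narasimhan and slope decompositions of \cite{BKT14,TW16,Ne23}, and an argument of \cite{SV01}. The idea of reaching Drinfeld's realization by conjugating with a factor of a universal matrix is due to S.~Khoroshkin and V.~Tolstoy \cite{KT94}. Factorizations of $\Upsilon$ in finite type appear in \cite{DK19,WZ23}, and an affine analog is anticipated in \cite{ALPV26}.

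In Section \ref{sec:QSP} we fix notation and recall the Letzter map. Section \ref{sec:parabolic} concerns $U$ alone. The root subalgebras are determined in Section \ref{sec:root}, and Theorem I is proved in Section \ref{sec:PBW}. Section \ref{sec:second} completes the proof of Theorem II, and Section \ref{sec:affine} contains the affine results.

\section{Quantum symmetric pairs}\label{sec:QSP}
\subsection{The quantized enveloping algebra}
Let $\g$ be a symmetrizable Kac--Moody algebra with simple roots $\alpha_i$ for $i\in I$, root lattice $Q$ and Weyl group $W$. We work over $\K=\Q(q)$ with the conventions of \cite{Lu94}. The algebra $U$ has generators $E_i,F_i$ and $K_\gamma$ for $\gamma\in Q$. Put $K_i=K_{\alpha_i}$ and $\tF_i=F_iK_i$, so that
\[ \Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad \Delta(\tF_i)=\tF_i\ot 1+K_i\ot\tF_i. \]
Let $G$ be the subalgebra generated by all $\tF_i$. Then $U=U^+\ot U^0\ot G$. The algebra automorphism $\omega$ exchanges $E_i$ and $F_i$, inverts $K_\gamma$ and reverses the coproduct. The algebra antiautomorphism $\varrho$ exchanges $E_i$ and $\tF_i$, fixes $K_\gamma$ and preserves the coproduct.

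For $x\in U^+$ we write $\Delta(x)=\sum x'K_{\alpha''}\ot x''$ with $x'\in U^+$ and $x''\in U^+_{\alpha''}$. There is a symmetric form on $U^+$ with $(1,1)=(E_i,E_i)=1$ and $(x,yz)=\sum(x',y)(x'',z)$. It is anisotropic on each weight space by \cite[14.2.3]{Lu94}. Let ${}_ir$ and $r_i$ be adjoint to left and right multiplication by $E_i$. These operators satisfy ${}_ir\,r_j=r_j\,{}_ir$ and
\begin{align}\label{eq:comm}
 xF_i-F_ix=\frac{r_i(x)K_i-K_i^{-1}{}_ir(x)}{q_i-q_i^{-1}}\qquad\text{for }x\in U^+.
\end{align}
Let $T_i=T''_{i,1}$ be Lusztig's automorphism, so $T_i(E_i)=-\tF_i$. By \cite[37.3.2]{Lu94} there is a formal sum $\Lambda_i=1+\sum_{n>0}a_nF_i^n\ot E_i^n$ with
\begin{align}\label{eq:DeltaT}
 (T_i^{-1}\ot T_i^{-1})\Delta(T_iu)=\Lambda_i\Delta(u)\Lambda_i^{-1}\qquad\text{for }u\in U.
\end{align}
If $u\in U_\alpha$ and $\Delta(u)$ has a nonzero component in $U_\gamma\ot U_{\alpha-\gamma}$, we call $\gamma$ a \emph{left weight} and $\alpha-\gamma$ a \emph{right weight} of $u$. A left weight of a product is a sum of left weights of the factors, and similarly for right weights.

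\subsection{The coideal subalgebra $\cB$}
Let $(X,\tau)$ be an admissible pair \cite[Definition 2.3]{Ko14}. Thus $X\subset I$ is of finite type, with longest element $w_X$, and $\tau$ is a diagram involution which agrees with $-w_X$ on $X$. Put $\Theta=-w_X\tau$. The fixed lattice $Q^\Theta$ is spanned by the $\alpha_j$ for $j\in X$ and the $\alpha_i-\alpha_{\tau i}$. The restricted root lattice is $\Qb=Q/Q^\Theta$. We write $\bar\alpha$ for the class of $\alpha$ and $\Qb^+$ for the image of $Q^+$. The height $\hgt:\Qb\to\Z$ takes the value $1$ on $\bar\alpha_i$ for $i\notin X$. The letters $\mu,\nu$ always denote elements of $\Qb$, and $U_\mu$ is the corresponding restricted weight space. For $u\in U_\mu$ put
\[ S(u)=\{\nu\in\Qb\,|\,\Delta(u)\text{ has a nonzero component in }U_\nu\ot U_{\mu-\nu}\}. \]

Let $H$ be generated by $E_j,F_j$ for $j\in X$ and by $U^0_\Theta=\K[Q^\Theta]$. Write $U_X^\pm=H\cap U^\pm$ and
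\[ L_X=HU^0,\qquad P_X=U^+L_X,\qquad \cA=U^+H. \]
Choose $c_i\in\K^\times$ for $i\notin X$, with $c_i=c_{\tau i}$ whenever $(\alpha_i,\Theta\alpha_i)=0$. Compose $T_{w_X}\omega\tau$ with the automorphism $u\mapsto q^{(\alpha,\Theta\alpha)/2}uK_{\Theta\alpha}$, $u\in U_\alpha$, and with a rescaling of the generators. This gives an automorphism $\vt$ of $U$ with
\[ \vt|_H=\id,\qquad \vt(K_\gamma)=K_{\Theta\gamma},\qquad \vt(E_i)=-c_iT_{w_X}(F_{\tau i})K_i\quad\text{for }i\notin X. \]
It satisfies $\vt(U_\mu)=U_{-\mu}$ and $\vt(\cA)=GH$. Since $\omega$ reverses the coproduct, Equation \eqref{eq:DeltaT} for $i\in X$ shows that
\begin{align}\label{eq:Stheta}
 S(\vt(u))=S(u)-\mu\qquad\text{for }u\in U_\mu.
\end{align}

The algebra $\cB$ is generated by $H$ and the elements $B_i=E_i+\vt(E_i)$ for $i\notin X$. It is the image under $\omega$ of the algebra $B_{\mathbf c,\mathbf 0}$ of \cite{Ko14}. We use two facts from \cite[Propositions 5.2, 6.2]{Ko14}. First, $\Delta(\cB)\subset U\ot\cB$. Second, put $B_j=E_j$ for $j\in X$. If a set of monomials in the $E_i$ is a basis of $U^+$, then the same monomials in the $B_i$ are a basis of $\cB$ as a module over $U^0_\Theta U_X^-$. It follows that every $a\in\cB\setminus H$ has the form
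\begin{align}\label{eq:ends}
 a=x+\dots+\vt(x),
\end{align}
where $0\ne x\in\cA$ has height $n>0$ and the omitted terms have heights strictly between $-n$ and $n$. Every such $x$ occurs.

\subsection{The Letzter map}
Let $p:U\to P_X$ be the projection along the sum of all $U^+U^0G_{-\nu}$ with $\nu\neq0$. Its kernel is a left ideal, a right $L_X$-module and a coideal. Compose $p$ with the projection of $P_X=\bigoplus_{\mu\in\Qb}\cA K_\mu$ onto $\cA$. The result is the \emph{Letzter map} $\psi:U\to\cA$. It preserves weights and is right $H$-linear. As $\Delta(\cA K_\mu)\subset P_X\ot\cA K_\mu$, it satisfies $(p\ot\psi)\Delta=\Delta\psi$.

For $x\in U^+_\alpha$ and $y\in G_{-\beta}$ define linear maps on $U$ by
\begin{gather*}
 p_+(xK_\gamma y)=\epsilon(y)\,xK_\gamma,\qquad \varpi(xK_\gamma y)=\epsilon(x)\,K_{-\beta}y,\\
 \eta(xK_\gamma y)=\epsilon(x)\epsilon(y)\,\zeta^{\bar\gamma}.
\end{gather*}
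Here the $\zeta^\mu$ are the standard basis of $\K[\Qb]$. The maps $p_+$ and $\eta$ factor through $p$, and
\begin{align}\label{eq:recover}
 (p_+\ot\varpi)\Delta(xK_\gamma y)=xK_{\gamma+\beta}\ot K_{-\beta}y.
\end{align}
In particular, if $u$ has a nonzero component in $U_\alpha^+U^0G$, then $(p\ot\id)\Delta(u)$ has a nonzero component whose first leg has weight $\alpha$.

Let $U^{[\mu]}$ be the span of the above elements $xK_\gamma y$ with $\bar\alpha+\bar\gamma+\bar\beta=\mu$. Then $U=\bigoplus_\mu U^{[\mu]}$, and
\begin{align}\label{eq:homog}
 u\in U^{[\mu]}\quad\Longleftrightarrow\quad(\eta\ot\id)\Delta(u)=\zeta^\mu\ot u.
\end{align}

\begin{lem}\label{lem:b}
The map $\psi$ restricts to a bijection $\cB\to\cA$. Its inverse $\sfb$ has the following properties for $x\in\cA_\mu$.
\begin{enumerate}
\item The components of $\sfb(x)$ of largest and smallest height are $x$ and $\vt(x)$. All weights of $\sfb(x)$ lie in $\mu+2\Qb$.
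\item $(p\ot\id)\Delta(\sfb(x))=(\id\ot\sfb)\Delta(x)$.
\item $\sfb(x)\in U^{[\mu]}$ and $\eta(\sfb(x))=\epsilon(\sfb(x))\,\zeta^\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
For $a$ as in \eqref{eq:ends} the element $\psi(a)-x$ has height less than $n$. This gives the bijection and the first part of (1). The generators of $\cB$ are homogeneous modulo $2\Qb$, which gives the second part. Both sides of (2) lie in $P_X\ot\cB$ and have the same image under $\id\ot\psi$. For (3) apply $\eta\ot\id$ to (2).
\end{proof}

Let $\Upol$ be the sum of all $U^+K_\gamma G$ with $\bar\gamma\in\Qb^+$. By \eqref{eq:comm} it is a subalgebra, and it is also the sum of the corresponding spaces $GK_\gamma U^+$. It contains $\cB$. The summands with $\bar\gamma\neq0$ form an ideal $\mathfrak K$, and $\ker\psi\cap\Upol$ is a left ideal containing $\mathfrak K$. Hence $u\cdot y=\psi(uy)$ defines an action of $\Upol$ on $\cA$, and $\psi(ua)=u\cdot\psi(a)$ for $a\in\Upol$.

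Here $\cA$ acts by left multiplication and $\mathfrak K$ acts by zero. For $i\notin X$, Equation \eqref{eq:comm} shows that $\tF_i$ acts on $U^+\ot U^0_\Theta U_X^-$ as a multiple of ${}_ir\ot\id$. This operator has the form $(f\ot\id)\Delta$ for a functional $f$ on $U_{\bar\alpha_i}$. So $\bar\alpha_i+S(\tF_i\cdot y)\subset S(y)$, and the same inclusion is clear for $i\in X$. For $y\in\cA_\mu$ and $g\in U^0_\Theta G_{-\nu}$ we obtain
\begin{align}\label{eq:contract}
 g\cdot y\neq0\quad\Longrightarrow\quad\nu\in S(y).
\end{align}

\section{Parabolic subalgebras of $U$}\label{sec:parabolic}
Fix a linear form $\ell:\Qb\to\R$ and view it as a form on $Q$. The results of this section apply to arbitrary forms on $Q$, since we may take $X=\emptyset$ and $\tau=\id$.

\subsection{The slope decomposition of $U^+$}
The \emph{slope} of $\gamma\in Q^+\setminus\{0\}$ is $\ell(\gamma)/\hgt(\gamma)$ if $\hgt(\gamma)>0$, and $-\infty$ otherwise. For $s\in\R$ consider the spans of all weight vectors in $U^+$ with the following properties:
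\begin{itemize}
\item for $U^+(>s)$, all nonzero right weights have slope $>s$;
\item for $U^+(\le s)$, all nonzero left weights have slope $\le s$;
\item for $U^+(s)$, all nonzero right weights have slope $\ge s$ and all nonzero left weights have slope $\le s$.
\end{itemize}
These three spaces are subalgebras.

\begin{lem}\label{lem:HN}
The multiplication map $U^+(>s)\ot U^+(\le s)\to U^+$ is an isometric isomorphism.
\end{lem}
\begin{proof}
Replacing $\ell$ by $\ell-s\hgt$ we may assume that $s=0$. Take weight vectors $x,z\in U^+(>0)$ and $y,w\in U^+(\le0)$. Then $(xy,zw)$ is a linear combination of the products $(x,z'w')(y,z''w'')$. Suppose that such a product is nonzero. The weight of $w'$ is a left weight of $w$ and a right weight of $x$, so it is zero. The weight of $z''$ vanishes for the same reason. Hence $(xy,zw)=(x,z)(y,w)$, and the map is isometric and injective.

As the form is anisotropic, we have
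\[ U^+=U^+(>0)\oplus\sum_{\beta\ne0,\ \ell(\beta)\le0}U^+U^+_\beta=U^+(\le0)\oplus\sum_{\ell(\beta)>0}U^+_\beta U^+. \]
Fix $\alpha$ and apply these two decompositions to the two factors of $U^+_\gamma U^+_{\alpha-\gamma}$. Modulo the image of the multiplication map we obtain a sum of spaces $U^+_{\gamma'}U^+_{\alpha-\gamma'}$. In each of them either $\ell(\gamma')>\ell(\gamma)$, or $\ell(\gamma')=\ell(\gamma)$ and $\gamma'<\gamma$. Only finitely many $\gamma$ occur, so surjectivity follows by induction.
\end{proof}

Let $\n(s)$ and $\n(>s)$ be the sums of the positive root spaces of slope $s$ and of slope $>s$.

\begin{prop}\label{prop:slopes}
Multiplication in order of decreasing slope is an isometric isomorphism
\[ \Big(\bigotimes_{s\in\R}U^+(s)\Big)\ot U_X^+\longrightarrow U^+. \]
The factors of slope $>s$ multiply to $U^+(>s)$, and the remaining factors multiply to $U^+(\le s)$. For $q\to1$ the algebras $U^+(s)$ and $U^+(>s)$ specialize to $U(\n(s))$ and $U(\n(>s))$.
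\end{prop}
\begin{proof}
Consider only the finitely many weights below a given one. Choose $t<s$ such that none of them has its slope in $(t,s)$. By Lemma \ref{lem:HN} the space $U^+$ is the orthogonal sum of the spaces $U^+(>t)_\gamma\,U^+(\le t)$. If $\gamma$ has slope $>s$, this summand is orthogonal to $U^+(\le s)$. Otherwise $U^+(>t)_\gamma=U^+(s)_\gamma$, and the summand lies in $U^+(\le s)$. Thus $U^+(\le s)=U^+(s)\ot U^+(\le t)$ isometrically. Moreover $U^+(\le s)$ equals $U^+$ for large $s$ and $U_X^+$ for very negative $s$. This proves the first statement. The second follows by counting dimensions.

The character of $U^+$ is that of $U(\n^+)$. Taking logarithms and separating slopes shows that $U^+(s)$ has the character of $U(\n(s))$. Its specialization consists of elements which satisfy the same conditions on left and right weights. Since the symmetrization map $S(\n^+)\to U(\n^+)$ is an isomorphism of coalgebras, such elements lie in $U(\n(s))$. The characters force equality. The same argument applies to $U^+(>s)$.
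\end{proof}

\subsection{Levi subalgebra and nilradical}
We grade $U$ by $\ell$ and use the notation $U_{\ge0}$, $U_{>0}$, $U_{=0}$ and so on for this grading. Let $\pi:U\to U_{=0}$ be the projection and put $\Delta_\ell=(\pi\ot\pi)\Delta$. Define subalgebras
\begin{align*}
 \cP&=\{u\,|\,\Delta(u)\in U\ot U_{\ge0}\},\qquad \cL=\cP\cap U_{=0},\\
 \cN&=\{u\,|\,\Delta(u)\in u\ot1+U\ot U_{>0}\}.
\end{align*}
Let $\cL^+,\cN^+$ be the intersections of $\cL,\cN$ with $U^+$, and let $\cL^-,\cN^-$ be their intersections with $G$. Then $\cN^+=U^+(>0)$. Proposition \ref{prop:slopes} gives $\cL^+=U^+(0)U_X^+$. It also gives $\cP\cap U^+=\cN^+\cL^+$, because $\cP\cap U^+$ is orthogonal to $U^+U^+_\gamma$ if $\ell(\gamma)<0$. Apply this to $-\ell$ and use $\varrho$ to obtain $\cP\cap G=\cL^-\cN^-$.

\begin{prop}\label{prop:parabolic}
\begin{enumerate}
\item Multiplication gives $\cN=\cN^+\ot\cN^-$, $\cL=\cL^+\ot U^0\ot\cL^-$ and $\cP=\cN\ot\cL$.
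\item $(\cL,\Delta_\ell)$ is a Hopf algebra, and $\vt(\cL)=\omega(\cL)=\cL$. The algebra $\cL^+$ is generated by weight vectors $e$ such that $\Delta_\ell(e)=e\ot1+K_\alpha\ot e$, where $\alpha$ is the weight of $e$. We call these \emph{primitive}.
\item The algebra $\cN$ is stable under the left adjoint action $\triangleright$ of $(\cL,\Delta_\ell)$.
\end{enumerate}
\end{prop}
\begin{proof}
Filter $U$ by the number of generators $E_i,\tF_i$. In the associated graded algebra $U^+\ot U^0\ot G$ the three factors commute up to scalars. Let $u\in\cP$. Consider the terms of $\Delta(u)$ of top filter degree whose second leg lies in $U^+U^0$, and then those whose second leg lies in $U^0G$. They show that the symbol of $u$ lies in $(\cP\cap U^+)\ot U^0\ot(\cP\cap G)$. By induction on the filter degree, $\cP=\cN^+\ot\cN^-\ot\cL^+\ot U^0\ot\cL^-$. The part of degree zero is $\cL$.

By coassociativity $\Delta(\cP)\subset U\ot\cP$. The map $\pi$ is multiplicative on $\cP$, so $\rho=(\id\ot\pi)\Delta$ is an algebra homomorphism $\cP\to U\ot\cL$. An element $u\in U_{=0}$ lies in $\cL$ exactly if $\Delta(u)\in U_{\le0}\ot U$. Coassociativity now shows that $\rho(\cL)=\Delta_\ell(\cL)\subset\cL\ot\cL$, so $\cL$ is a bialgebra. We have $\rho(nl)=(n\ot1)\Delta_\ell(l)$ for $n\in\cN^+\cN^-$ and $l\in\cL$. As $\cN$ is the space of coinvariants of $\rho$, this proves (1).

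A weight vector in $\cL^+$ of nonzero weight is primitive exactly if it is orthogonal to all products of two such vectors. By anisotropy the primitive elements generate $\cL^+$. The same holds for $\cL^-$. So $\cL$ is generated by invertible grouplike elements and skew primitive elements, and hence has an antipode. It is stable under $\vt$ by \eqref{eq:Stheta}, and under $\omega$ because $\omega$ reverses the coproduct. Finally $\rho(l\triangleright n)=(l\triangleright n)\ot1$ for $l\in\cL$ and $n\in\cN$, which gives (3).
\end{proof}

\section{The root vectors}\label{sec:root}
\subsection{Leading terms}
For $0\neq u\in U$ let $\deg_\ell(u)$ be the largest value of $\ell$ on a weight of $u$, and let $\ini_\ell(u)$ be the component of that degree. Let $\cC$ be the span of the elements $\ini_\ell(a)$ for $a\in\cB$. This is the associated graded algebra of $\cB$ for the filtration by $\deg_\ell$.

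\begin{lem}\label{lem:C}
Every nonzero $a\in\cB$ satisfies $\deg_\ell(a)\ge0$. Moreover, $\Delta(\cC)\subset U\ot\cC$, $\cC\subset\cP$ and $\cC\cap L_X=H$.
\end{lem}
\begin{proof}
If $\mu$ is a weight of the element $x$ in \eqref{eq:ends}, then $\mu$ and $-\mu$ are both weights of $a$. This proves the first claim. If in addition $\deg_\ell(a)=0$ then $\ell(\mu)=0$, so $x$ is a part of $\ini_\ell(a)$. Hence $\ini_\ell(a)\in L_X$ forces $a\in H$.

Let $f$ be a functional on $U$ supported in degree $d$. The element $(f\ot\id)\Delta(a)$ of $\cB$ has degree at most $\deg_\ell(a)-d$, and its component of that degree is $(f\ot\id)\Delta(\ini_\ell a)$. So $\cC$ is a left coideal. As it lies in $U_{\ge0}$, it lies in $\cP$.
\end{proof}

We will use this lemma in the following way. The elements of $L_XG\cap U^{[\mu]}$ of weight $-\nu$ form the space $G_{-\nu}HK_{\mu-\nu}$. Let $z$ be such an element, and let $f$ be a functional supported on $U_{-\nu}$ with $f(z)\ne0$. Then $(f\ot\id)\Delta(z)$ lies in $HK_{\mu-\nu}$, and the counit shows that it is nonzero. Therefore
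\begin{align}\label{eq:extract}
 (f\ot\id)\Delta(z)\in\cC\quad\Longrightarrow\quad\nu=\mu.
\end{align}

The next theorem is the key result of this paper.

\begin{thm}\label{thm:degree}
Let $x=\sum_\mu x_\mu\in\cA$ be nonzero, with $x_\mu\in\cA_\mu$. Then
\[ \deg_\ell\sfb(x)=\max\{\ell(2\nu-\mu)\,|\,x_\mu\neq0,\ \nu\in S(x_\mu)\}. \]
\end{thm}
\begin{proof}
The subspaces $U^{[\mu]}$ are independent and spanned by weight vectors. By Lemma \ref{lem:b}(3) we may therefore assume that $x\in\cA_\mu$. Let $d$ and $m$ denote the left and the right hand side.

Let $\nu\in S(x)$. Choose a functional $f$ on $U_\nu$ such that $y=(f\ot\id)\Delta(x)\in\cA_{\mu-\nu}$ is nonzero. By Lemma \ref{lem:b}(2) we have $\sfb(y)=(fp\ot\id)\Delta(\sfb(x))$. The weight $\nu-\mu$ occurs in $\sfb(y)$, so the weight $2\nu-\mu$ occurs in $\sfb(x)$. Hence $d\ge m$.

For the converse we use induction on $\hgt(\mu)$. Assume that $d>m$ and put $z=\ini_\ell\sfb(x)$. For $y$ as above, coassociativity gives $\nu+S(y)\subset S(x)$. If $\nu\neq0$, the induction hypothesis yields $\ell(\nu)+\deg_\ell\sfb(y)\le m$. Now compare the components of total degree $d$ in Lemma \ref{lem:b}(2). They show that all first legs of $(p\ot\id)\Delta(z)$ have height zero. By \eqref{eq:recover} this means that $z\in L_XG$.

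Write $z=\sum_\nu z_\nu$ with $z_\nu\in G_{-\nu}HK_{\mu-\nu}$, and choose $\nu$ of maximal height with $z_\nu\ne0$. Let $f$ be supported on $U_{-\nu}$ with $f(z_\nu)\neq0$. By maximality $(f\ot\id)\Delta(z_\nu)=(f\ot\id)\Delta(z)$, and this element lies in $\cC$. So $\nu=\mu$ by \eqref{eq:extract}. But then $d=\ell(-\mu)\le m$ because $0\in S(x)$, a contradiction.
\end{proof}

\subsection{The root subalgebras}
Recall the definition \eqref{eq:Bell} of $\cB_\ell$. Put $\cB_\ell^\circ=\pi(\cB_\ell)=\cC\cap U_{=0}$.

\begin{thm}\label{thm:Levi}
One has $\cB_\ell=\sfb(\cL^+H)$. The map $\pi$ is an algebra isomorphism from $\cB_\ell$ onto the left coideal subalgebra $\cB_\ell^\circ$ of $(\cL,\Delta_\ell)$. If $e\in\cL^+$ is primitive of weight $\alpha$ with $\bar\alpha\ne0$, then
\begin{align}\label{eq:primitive}
 \pi(\sfb(e))=e+\vt(e)+\lambda_eK_\alpha\qquad\text{with }\lambda_e=\epsilon(\sfb(e)).
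\end{align}
These elements and $H$ generate $\cB^\circ_\ell$.
\end{thm}
\begin{proof}
For $0\neq x\in\cA_\mu$ we have $0,\mu\in S(x)$. By Theorem \ref{thm:degree}, $\sfb(x)$ lies in $\cB_\ell$ exactly if $\ell(\mu)=0$ and $\ell\le0$ on $S(x)$. This says that $x\in\cL$. Proposition \ref{prop:parabolic}(1) gives $\cL\cap\cA=\cL^+H$, which proves the first statement. The second follows from Lemma \ref{lem:C}.

Put $z=\pi(\sfb(e))-e$. In Lemma \ref{lem:b}(2) take the component in which both legs have degree zero. It reads $(p\ot\id)\Delta_\ell(z)=K_\alpha\ot z$. As $z\in\cL^+U^0\cL^-$, Equation \eqref{eq:recover} shows that $z\in L_XG$. So $z=\sum_\nu z_\nu$ with $z_\nu\in G_{-\nu}HK_{\bar\alpha-\nu}$ and $\ell(\nu)=0$. Moreover $z_{\bar\alpha}=\vt(e)$.

Suppose that $z_\nu\neq0$ for some $\nu\notin\{0,\bar\alpha\}$, and choose such a $\nu$ of maximal height. Let $f$ be supported on $U_{-\nu}$ with $f(z_\nu)\ne0$. Since $e$ is primitive we have $\bar\alpha-\nu\notin S(e)$. By \eqref{eq:Stheta} the map $(f\ot\id)\Delta$ kills $\vt(e)$. It also kills $e$ and all other $z_{\nu'}$ with $\nu'\neq\nu$. Hence $(f\ot\id)\Delta(z_\nu)\in\cC$, which contradicts \eqref{eq:extract}.

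Thus $z=\vt(e)+z_0$ with $z_0\in L_X$ and $\Delta(z_0)=K_\alpha\ot z_0$. This gives $z_0=\epsilon(z_0)K_\alpha$ and proves \eqref{eq:primitive}. The last statement follows by induction on the height, because $\cL^+H$ is generated by $H$ and the elements $e$.
\end{proof}

The generators \eqref{eq:primitive} have the same shape as the generators of a quantum symmetric pair coideal subalgebra with non-standard parameters. The pair $(\cL,\cB^\circ_\ell)$ is also compatible with tensor products.

\begin{cor}\label{cor:coproduct}
One has $\Delta(\cB_\ell)\subset\cL\ot\cB_\ell+U_{<0}\ot\cB$, and $\id\ot\pi$ maps the first component of $\Delta(a)$ to $\Delta_\ell(\pi(a))$. Hence, if $Y$ is a $U$-module graded by $\ell$ and $M$ is a $\cB$-module, then $Y\ot M$ has a $\cB_\ell$-stable filtration with associated graded module $Y|_\cL\ot M|_{\cB_\ell}$.
\end{cor}
\begin{proof}
Write $\Delta(a)=\sum u_k\ot a_k$ with linearly independent homogeneous $u_k$ and with $0\neq a_k\in\cB$. Then $\deg_\ell(u_k)+\deg_\ell(a_k)\le0$ and $\deg_\ell(a_k)\ge0$. So either $u_k\in U_{<0}$, or $u_k\in U_{=0}$ and $a_k\in\cB_\ell$. Now apply Theorem \ref{thm:Levi}.
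\end{proof}

\subsection{Definition of the root vectors}\label{sec:defroot}
Let $\Gamma_s$ be a basis of $\n(s)$ consisting of root vectors, and let $\Gamma$ be the union of the $\Gamma_s$ for $s\in\R$. By Proposition \ref{prop:slopes} each $\gamma\in\Gamma_s$ is the specialization of a weight vector $E_\gamma\in U^+(s)$. We define
\[ B_\gamma=\sfb(E_\gamma)\qquad\text{for }\gamma\in\Gamma. \]
By Theorem \ref{thm:Levi} the root vectors of slope $s$ lie in
\begin{align}\label{eq:Bs}
 \cB(s)=\cB_{\ell-s\hgt}=\sfb(U^+(s))\ot H.
\end{align}

\begin{rem}
The braid group automorphisms of \cite{WZ23,Zh22b} have the form $a\mapsto T_{\mathbf r}(\Upsilon_i^{-1}a\Upsilon_i)$, up to rescaling and in our conventions. Here $\mathbf r$ is the simple reflection of the restricted Weyl group attached to $i$, and $\Upsilon_i-1$ has its weights in $\Z_{<0}\bar\alpha_i$. If $\ell(\alpha_i)\ge0$, conjugation by $\Upsilon_i$ does not change $\deg_\ell$. So the automorphism maps $\cB_\ell$ onto $\cB_{\ell\circ\mathbf r}$. In this way the known real root vectors lie in root subalgebras. We make no use of these automorphisms.
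\end{rem}

\section{The PBW theorem for $\cB$}\label{sec:PBW}
\subsection{Products of lifts}
\begin{prop}\label{prop:product}
For $x\in U^+$ and $y\in\cA$ one has
\[ \sfb(x)\,\sfb(y)=\sum\sfb\Big(x'\,\big(K_{\alpha''}\varpi(\vt(x''))\cdot y\big)\Big). \]
If $y\in\cA_\mu$, only terms with $\overline{\alpha''}\in S(y)$ contribute.
\end{prop}
\begin{proof}
Equation \eqref{eq:recover} and Lemma \ref{lem:b}(2) give $\sfb(x)=\sum x'K_{\alpha''}\varpi(\sfb(x''))$. The element $\sfb(x'')$ lies in $\Upol\cap U^{[\overline{\alpha''}]}$. Hence $K_{\alpha''}\varpi(\sfb(x''))$ is a sum of terms $K_{\alpha''-\beta}\,g$ with $g\in G_{-\beta}$ and $\overline{\alpha''}-\bar\beta\in\Qb^+$. If $\bar\beta\neq\overline{\alpha''}$, such a term lies in $\mathfrak K$. The other terms come from the component $\vt(x'')$ of $\sfb(x'')$. The formula now follows from $\psi(\sfb(x)\sfb(y))=\sfb(x)\cdot y$. The last statement is \eqref{eq:contract}.
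\end{proof}

\subsection{The PBW basis}
\begin{thm}\label{thm:PBW}
\begin{enumerate}
\item If $s_1>\dots>s_n$ and $x_k\in U^+(s_k)$, then
\[ \sfb(x_1\cdots x_n)=\sfb(x_1)\cdots\sfb(x_n). \]
\item Multiplication in order of decreasing slope is an isomorphism from the tensor product over $H$ of the algebras $\cB(s)$ onto $\cB$.
\item For any total ordering on $\Gamma$, the ordered monomials in the $B_\gamma$ are a basis of $\cB$ as a right $H$-module. Those involving only $\gamma\in\Gamma_s$ are a basis of $\cB(s)$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that the $x_k$ are weight vectors. Put $y=x_2\cdots x_n$. The form $\ell-s_1\hgt$ is negative on the nonzero elements of $S(y)$. On the other hand, the nonzero right weights of $x_1$ have positive height, and this form is nonnegative on them. So in Proposition \ref{prop:product} only the term $x_1\ot1$ of $\Delta(x_1)$ contributes. Statement (1) follows by induction on $n$.

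By Proposition \ref{prop:slopes} we have $\cA=\big(\bigotimes_sU^+(s)\big)\ot H$. Hence (2) follows from (1) and \eqref{eq:Bs}. By specialization, the ordered monomials in the $E_\gamma$ are a basis of the subalgebra $\bigcup_sU^+(>s)=\prod_sU^+(s)$. Those with $\gamma\in\Gamma_s$ are a basis of $U^+(s)$. These monomials are the components of largest height of the corresponding monomials in the $B_\gamma$. Statement (3) follows by induction on the height.
\end{proof}

This proves Theorem I. By (1), the map $\sfb$ takes monomials ordered by decreasing slope to products of lifts, with no terms of lower order. Thus Proposition \ref{prop:product} gives the commutation relations between root vectors of different slopes in terms of the product and coproduct of $U^+$.

\subsection{The associated graded algebra}
\begin{thm}\label{thm:graded}
One has $\cC=\cN\ot\cB_\ell^\circ$. The product in $\cC$ is given by $z\,n=\sum(z_{(1)}\triangleright n)z_{(2)}$ for $z\in\cB^\circ_\ell$ and $n\in\cN$, where $\Delta_\ell(z)=\sum z_{(1)}\ot z_{(2)}$.
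\end{thm}
\begin{proof}
Let $z\in\cC$. By Lemma \ref{lem:C} we may write $z=\sum n_kl_k$ with linearly independent $n_k\in\cN$ and with $l_k\in\cL$. The element $(\id\ot\pi)\Delta(z)=\sum(n_k\ot1)\Delta_\ell(l_k)$ lies in $\cP\ot\cB^\circ_\ell$. Apply $\id_\cN\ot\epsilon$ to the first leg to see that $l_k\in\cB_\ell^\circ$. Hence $\cC\subset\cN\cB^\circ_\ell$.

It remains to show that $\cN^\pm\subset\cC$. Let $x\in\cN^+$ have restricted weight $\mu$, and put $\ell'=\ell-\varepsilon\hgt$ for small $\varepsilon>0$. The form $\ell'$ is nonnegative on the right weights of $x$. So $\deg_{\ell'}\sfb(x)=\ell'(\mu)$ by Theorem \ref{thm:degree}. The weights of $\sfb(x)-x$ have smaller height than $\mu$, and hence $\ell$ is smaller than $\ell(\mu)$ on them. Therefore $\ini_\ell\sfb(x)=x$.

Now let $y\in\cN^-$ have restricted weight $-\mu$, and put $x=\vt^{-1}(y)\in\cA_\mu$. By \eqref{eq:Stheta} the form $\ell$ is negative on $S(x)\setminus\{0\}$. The same argument with $\ell'=\ell+\varepsilon\hgt$ gives $\deg_{\ell'}\sfb(x)=\ell'(-\mu)$ and $\ini_\ell\sfb(x)=\vt(x)=y$. The formula for the product holds by the definition of $\triangleright$.
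\end{proof}

\section{The second realization}\label{sec:second}
\subsection{Factorization of the quasi $K$-matrix}
Let $\widehat U$ be the algebra of formal sums of weight vectors whose weights lie in a finite union of sets $\alpha-Q^+$. The \emph{quasi $K$-matrix} is an element $\Upsilon=\sum_{\alpha\in Q^+}\Upsilon^\alpha$, with $\Upsilon^\alpha\in U^-_{-\alpha}$ and $\Upsilon^0=1$, such that
\begin{align}\label{eq:K}
 a\,\Upsilon=\Upsilon\,\vt^{-1}(a)\qquad\text{for all }a\in\cB.
\end{align}
It goes back to \cite{BW18,BK19}. For our parameters it exists by \cite[Section 7]{AV22} or \cite[Theorem 3.16]{WZ23}, after application of $\omega$. In the latter reference $\vt^{-1}(B_i)$ is written as $\sigma\tau(B_{\tau i})$, where $\sigma$ is the antiautomorphism which fixes $E_i,F_i$ and inverts $K_i$. For $\alpha=\sum n_i\alpha_i$ put $\chi(\alpha)=\prod_i(q_i^{-1}-q_i)^{-n_i}$.

\begin{lem}\label{lem:Upsilon}
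For $x\in U^+_\alpha$ one has $\epsilon(\sfb(x))=\chi(\alpha)\,(\omega(\Upsilon^\alpha),x)$.
\end{lem}
\begin{proof}
Define $\eta':U\to\K[\Qb]$ like $\eta$, but for the opposite order $U=G\ot U^0\ot U^+$. It is supported in weight zero and therefore extends to $\widehat U$. The automorphism $\vt^{-1}$ exchanges $P_X$ and $L_XG$ and acts on $\Qb$ by $-1$. Hence $\eta'\circ\vt^{-1}$ is $\eta$ followed by $\zeta^\mu\mapsto\zeta^{-\mu}$. By \eqref{eq:K} and Lemma \ref{lem:b}(3),
\[ \eta'(\sfb(x)\Upsilon)=\eta'(\vt^{-1}\sfb(x))=\epsilon(\sfb(x))\,\zeta^{-\bar\alpha}. \]
We compute the coefficient of $\zeta^{-\bar\alpha}$ on the left. The terms of $\sfb(x)-x$ which can contribute have the form $K_\gamma\tilde x$, with $\bar\gamma\in\Qb^+$ and with $\tilde x\in U^+$ of smaller height than $x$. They produce only powers $\zeta^\mu$ with $\hgt(\mu)>-\hgt(\alpha)$. So we may replace $\sfb(x)$ by $x$. By \eqref{eq:comm},
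\[ E_i\,\omega(y)\equiv\frac{K_i\,\omega({}_ir(y))-\omega(r_i(y))K_i^{-1}}{q_i-q_i^{-1}}\pmod{UE_i}\qquad\text{for }y\in U^+. \]
Apply this successively to the letters of a monomial $x$, starting with $y=\omega(\Upsilon^\alpha)$. For $i\notin X$ only the second term can contribute to $\zeta^{-\bar\alpha}$. For $i\in X$ the first term vanishes. Indeed, $\Upsilon$ commutes with $E_i$, so ${}_ir$ kills $\omega(\Upsilon^\alpha)$ and all its images under the $r_j$. The result is $\chi(\alpha)(\omega(\Upsilon^\alpha),x)$.
\end{proof}

\begin{prop}\label{prop:factor}
One has $\Upsilon=\prod_s\Upsilon(s)$, in order of decreasing slope. Here $\Upsilon(s)$ lies in the completion of $\omega(U^+(s))$, has constant term $1$, and has all its restricted weights in $2\Qb$.
\end{prop}
\begin{proof}
Define $\Upsilon(s)$ by $(\omega(\Upsilon(s)),x)=\chi(\alpha)^{-1}\epsilon(\sfb(x))$ for $x\in U^+(s)_\alpha$. The claim about weights follows from Lemma \ref{lem:b}(1). By Theorem \ref{thm:PBW}(1) the functional $\epsilon\circ\sfb$ is multiplicative along the decomposition of Proposition \ref{prop:slopes}, and it is the counit on $U_X^+$. That decomposition is isometric, so the product formula follows from Lemma \ref{lem:Upsilon}.
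\end{proof}

\subsection{The embedding $\Xi$}
Put $\Upsilon_-=\prod_{s>0}\Upsilon(s)$, $\Upsilon_0=\Upsilon(0)$ and $\Upsilon_+=\prod_{s<0}\Upsilon(s)$. All terms of $\Upsilon_--1$ have negative degree and all terms of $\Upsilon_+-1$ have positive degree. By Proposition \ref{prop:parabolic}(2) the element $\Upsilon_0$ lies in the completion of $\cL$. Define injective algebra homomorphisms $\Xi:\cB\to\widehat U$ and $\kappa:U\to\widehat U$ by
\[ \Xi(a)=\Upsilon_-^{-1}a\Upsilon_-,\qquad \kappa(u)=\Upsilon_0\,\vt^{-1}(u)\,\Upsilon_0^{-1}. \]

\begin{thm}\label{thm:second}
Let $a\in\cB$ with $\deg_\ell(a)=n$ and $\ini_\ell(a)=z$. Then all terms of $\Xi(a)$ have their degree in $[-n,n]$. The component of degree $n$ is $z$, and the component of degree $-n$ is $\kappa(z)$. In particular $\Xi(a)=\pi(a)=\kappa(\pi(a))$ for $a\in\cB_\ell$.
\end{thm}
\begin{proof}
The definition shows that $\Xi(a)$ equals $z$ plus terms of degree less than $n$. By \eqref{eq:K} we also have
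\[ \Xi(a)=\Upsilon_0\Upsilon_+\,\vt^{-1}(a)\,\Upsilon_+^{-1}\Upsilon_0^{-1}. \]
As $\vt^{-1}$ reverses degrees, this equals $\kappa(z)$ plus terms of degree greater than $-n$.
\end{proof}

The proof of Theorem II is now complete.

\section{Commutation relations in affine type}\label{sec:affine}
\subsection{Loop gradings}
From now on $\g$ is affine, twisted or not. Choose the node $0\in I$ as in the loop realization and put $I_0=I\setminus\{0\}$. Thus $\alpha_0$ has coefficient $1$ in $\delta$, and every root is congruent modulo $\delta$ to a multiple of a root of the finite dimensional subalgebra $\g_{I_0}$. A nonzero form $\ell:Q\to\Z$ with $\ell(\delta)=0$ is a \emph{standard loop grading} if $\ell(\alpha_i)\in\{0,1\}$ for all $i\in I_0$. A \emph{loop grading} is a conjugate of a standard one under $W_{I_0}$.

Let $\ell$ be standard and let $\g_m$ be the component of degree $m$. Decompose $\g$ by the coefficient of $\alpha_0$ into finite dimensional $\g_{I_0}$-modules. On each of them $\ell$ is the eigenvalue of a dominant element of the Cartan subalgebra of $\g_{I_0}$, so their lowest weight vectors have degree at most zero. Hence
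\begin{align}\label{eq:generate}
 \g_m=[\g_1\cap\g_{I_0},\,\g_{m-1}]\qquad\text{for }m\ge1.
\end{align}

\begin{lem}\label{lem:loop}
Let $\ell_1:\Qb\to\R$ be nonzero with $\ell_1(\delta)=0$. There is a loop grading $\ell$ which factors through $\Qb$ and has the same sign as $\ell_1$ on every root.
\end{lem}
\begin{proof}
Conjugate $\ell_1$ by $W_{I_0}$ so that it is nonnegative on $I_0$, replace its positive values there by $1$, and conjugate back. This gives a loop grading $\ell$ with the required signs. By \eqref{eq:generate}, if $\ell_1(\alpha)>0$ then $\ell(\alpha)$ is the largest number of terms in a decomposition of the root $\alpha$ into roots on which $\ell_1$ is positive. The map $-\Theta$ permutes the roots and fixes $\ell_1$. So it fixes $\ell$, and $\ell$ vanishes on $Q^\Theta$.
\end{proof}

If $\Qb$ has rank one, every restricted root is a multiple of $\bar\delta$ and there is nothing to do. Otherwise Lemma \ref{lem:loop} applies. For generic $\ell_1$ it gives a loop grading which vanishes exactly on the roots $\alpha$ with $\bar\alpha\in\Q\bar\delta$. In that case $\cB_\ell$ is the algebra of imaginary root vectors.

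\subsection{The currents}
Let $\ell$ be a loop grading and let $V$ be the component of $\cN$ of degree one. By Propositions \ref{prop:slopes} and \ref{prop:parabolic} it is an $\cL$-module with the character of $\g_1$.

\begin{prop}\label{prop:currents}
The algebra $\cN$ is generated by $V$.
\end{prop}
\begin{proof}
Write $\cN_\ell$ for the nilradical of an arbitrary form $\ell$ on $Q$. If $\ell(\alpha_i)>0$, then $\Lambda_i\in1+U\ot U_{>0}$. Hence \eqref{eq:DeltaT} gives an isomorphism of graded algebras
\begin{align}\label{eq:TN}
 T_i:\cN_\ell\longrightarrow\cN_{\ell\circ s_i}\qquad\text{if }\ell(\alpha_i)>0.
\end{align}
So we may assume that $\ell$ is standard. By \eqref{eq:generate} the Lie algebra $\n(>0)$ is generated in degree one. By specialization the same holds for $\cN^+$.

Choose a translation $t\in W$ with $t^{-1}(\alpha)=\alpha+c\,\ell(\alpha)\delta$ for some $c>0$. Repeating a reduced expression of $t$ gives an infinite reduced word $s_{i_1}s_{i_2}\cdots$. The roots $\beta_k=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k})$ are exactly the positive roots with $\ell(\beta_k)<0$. By \eqref{eq:TN} the map $T_t$ is a graded automorphism of $\cN$, and the elements
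\[ y_k=T_{i_1}\cdots T_{i_{k-1}}(\tF_{i_k})=-T_{i_1}\cdots T_{i_k}(E_{i_k}) \]
lie in $\cN\cap G=\cN^-$. Their ordered monomials are linearly independent by \cite[38.2]{Lu94}, so they span $\cN^-$ by the character formula. For large $n$ the element $T_t^{-n}(y_k)$ has the form $-T_{i_N}^{-1}\cdots T_{i_{k+1}}^{-1}(E_{i_k})$ and lies in $\cN\cap U^+=\cN^+$. Thus $y_k$ lies in the subalgebra generated by $V$, and the claim follows from $\cN=\cN^+\cN^-$.
\end{proof}

The automorphism $T_t$ shifts the weights of $V$ by a nonzero multiple of $\delta$. So $V$ is a free $\K[T_t^{\pm1}]$-module of finite rank, and a basis of this module gives finitely many currents. Suppose that $\g$ is untwisted and $\ell(\alpha_i)=1$ for all $i\in I_0$. Then \eqref{eq:TN} shows that $V$ is spanned by the generators $x^+_{i,k}$ of \cite{Be94}, and $\cN$ is one half of Drinfeld's realization.

\subsection{The presentation}
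Let $\ell$ be a loop grading which factors through $\Qb$. The parity of $\ell$ defines a $\Z/2$-grading of $\cB$. By Lemma \ref{lem:C} an odd element of degree at most zero vanishes, and so does an even element of negative degree. In particular $\cB_\ell$ is even. By Theorem \ref{thm:graded}, each nonzero $v\in V$ is the leading term of a unique odd element $\beta(v)\in\cB$, which depends linearly on $v$. Explicitly, $\beta(v)=\sfb(v)$ for $v\in V\cap U^+$ and $\beta(v)=\sfb(\vt^{-1}v)$ for $v\in V\cap G$. For $z\in\cB_\ell^\circ$ let $\beta(z)\in\cB_\ell$ be its preimage under $\pi$.

Let $\cT=T(V)\rtimes\cB_\ell^\circ$ be the smash product. It is graded by tensor degree, and multiplication in $U$ defines a homomorphism $\cT\to\cC$. Let $\mathcal Z\subset T(V)$ be any homogeneous set of defining relations of $\cN$. Define a linear map $D:T(V)\to\widehat U$ by
\[ D(v_1\ot\dots\ot v_n)=\sum_{j=1}^nv_1\cdots v_{j-1}\,\kappa(v_j)\,v_{j+1}\cdots v_n. \]

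\begin{thm}\label{thm:Drinfeld}
\begin{enumerate}
\item For $v\in V$ and $z\in\cB^\circ_\ell$ one has $\Xi(\beta(v))=v+\kappa(v)$, $\Xi(\beta(z))=z$ and
\begin{align}\label{eq:smash}
 \beta(z)\beta(v)=\sum\beta(z_{(1)}\triangleright v)\,\beta(z_{(2)}).
\end{align}
So $\beta$ extends to an algebra homomorphism $\cT\to\cB$.
\item Let $r\in\mathcal Z$ have degree $n$. For $1\le k\le n/2$ one can choose successively $r_k\in\cT$ of degree $n-2k$, whose image in $\cC$ is the component of degree $n-2k$ of $\Xi\beta(r-r_1-\dots-r_{k-1})$. The image of $r_1$ is $D(r)$.
\item The homomorphism $\beta$ is surjective. Its kernel is generated by the elements $r-r_1-r_2-\cdots$ for $r\in\mathcal Z$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{prop:factor} the map $\Xi$ preserves parity. So $\Xi(\beta(v))$ has no component of degree zero, and the first two formulas follow from Theorem \ref{thm:second}. The two sides of \eqref{eq:smash} are odd of degree at most one. Their components of degree one agree by Theorem \ref{thm:graded}, so they are equal.

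The homomorphism $\beta$ is filtered, and its associated graded map is $\cT\to\cC$. By Theorem \ref{thm:graded} and Proposition \ref{prop:currents} this map is surjective and its kernel is generated by $\mathcal Z$. In particular $\beta$ is surjective.

Let $r\in\mathcal Z$. Then $\beta(r)$ has degree less than $n$, and hence at most $n-2$ by parity. Assume inductively that $a=\beta(r-r_1-\dots-r_{k-1})$ has degree at most $n-2k$. By Theorem \ref{thm:second}, the elements $a$ and $\Xi(a)$ have the same component of degree $n-2k$. It lies in $\cC$, so $r_k$ exists, and $a-\beta(r_k)$ has degree at most $n-2k-2$. Expanding $\Xi\beta(r)$ by (1) shows that the image of $r_1$ is $D(r)$. This proves (2).

Once the degree is negative the element vanishes, so $r-r_1-r_2-\cdots\in\ker\beta$. The leading term of any element of $\ker\beta$ lies in the ideal generated by $\mathcal Z$. Hence the element can be reduced to smaller degree by the relations just found, and (3) follows by induction.
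\end{proof}

For relations of degree two or three only $r_1$ occurs. For example, a relation $\sum v\,v'=0$ in $\cN$ becomes
\begin{align}\label{eq:quadratic}
 \sum\beta(v)\beta(v')=\beta\Big(\sum v\,\kappa(v')+\kappa(v)\,v'\Big)\in\cB_\ell.
\end{align}
Relations \eqref{eq:smash} and \eqref{eq:quadratic} generalize two of the three Onsager relations. The remaining one takes the following form.

\begin{cor}\label{cor:commute}
Assume that $\ell$ vanishes on no real root. Then $\cB_\ell$ is a commutative polynomial algebra over $U^0_\Theta$, with $\dim\g_{m\delta}$ generators $\sfb(e)$ for each $m\ge1$. Here $e$ runs through a basis of the primitive elements of $\cL^+$. Moreover,
\[ [\sfb(e),\beta(v)]=\beta\big([e,v]+[\vt(e),v]\big)\qquad\text{for }v\in V. \]
\end{cor}
\begin{proof}
The assumption forces $X=\emptyset$, and all weights of $\cL^+$ are multiples of $\delta$. Let $e,e'$ be primitive of weights $\alpha,\alpha'$. As $K_\delta$ is central, $[e,e']$ is primitive. So it is orthogonal to itself and vanishes. Hence $\cL^+$ is the polynomial algebra on its primitive elements, and their number is given by the character.

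By \eqref{eq:Stheta} the element $\vt(e)\in G_{-\alpha}$ satisfies $\Delta_\ell(\vt e)=\vt e\ot1+K_\alpha\ot\vt e$. Put $z=\pi([\sfb(e),\sfb(e')])$. Then \eqref{eq:primitive} gives $\Delta_\ell(z)=z\ot1+K_{\alpha+\alpha'}\ot z$. Since $[e,e']=0$, we have $z=\pi(\sfb(x))$ for some $x$ of smaller height than $\mu=\bar\alpha+\overline{\alpha'}$. By Lemma \ref{lem:b}(3) the element $z$ has no component in $U^{[\mu]}$. Apply $\eta\ot\id$ to the formula for $\Delta_\ell(z)$ and compare the coefficients of $\zeta^\mu$, using \eqref{eq:homog}. This shows that $z$ is a scalar, and $z=0$ because $\epsilon(z)=0$.

The first statement now follows from Theorem \ref{thm:Levi}, and the second from \eqref{eq:smash}.
\end{proof}

\begin{ex}\label{ex:Onsager}
Consider the $q$-Onsager algebra with $c_0=c_1=1$ and $\ell(\alpha_1)=1=-\ell(\alpha_0)$. The space $V$ has a basis $(x_n)_{n\in\Z}$, with $x_n=E_{n\delta+\alpha_1}$ and $x_{-n-1}=\vt(E_{n\delta+\alpha_0})$ for $n\ge0$ in the notation of \cite{Da93}. Drinfeld's relations imply that
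\[ r^{(m)}=-x_{-1}\ot x_{m-1}+q^{-2}x_{m-1}\ot x_{-1}+(q^{-2}-1)\sum_{j=0}^{m-2}x_j\ot x_{m-2-j} \]
vanishes in $\cN$ for all $m\ge1$. The element $\beta(r^{(1)})=-B_0B_1+q^{-2}B_1B_0$ is the root vector $B_\delta$ of \cite{BK20}, and $\pi(B_\delta)=E_\delta+\vt(E_\delta)$. By \eqref{eq:smash},
\[ [B_\delta,\beta(x_n)]=[2]_q\big(\beta(x_{n-1})-\beta(x_{n+1})\big). \]
This is the recursion satisfied by the real root vectors of \cite{BK20}, so $\beta(x_n)=B_{n\delta+\alpha_1}$. Hence $\beta(r^{(m)})$ is precisely the element $B_{m\delta}$ defined in \cite[Section 3.2]{BK20}, including its terms of lower order. By \eqref{eq:quadratic} it lies in $\cB_\ell$. Thus the commutativity of the $B_{m\delta}$ is a special case of Corollary \ref{cor:commute}.
\end{ex}

\begin{ex}
Let $\g=\widehat{\mathfrak{sl}}_{2n}$ with $n\ge2$, $X=\{1,3,\dots,2n-1\}$ and $\tau=\id$. This is affine type AII, which is not quasi-split. Let $\ell$ be the standard loop grading with $\ell(\alpha_i)=1$ for even $i\ne0$ and $\ell(\alpha_i)=0$ for odd $i$. Then $\cL$ is a quantization of the loop algebra of $\mathfrak s(\mathfrak{gl}_2^{\,n})$, and $V$ consists of $n-1$ currents with values in $2\times2$ matrices. The algebra $\cB_\ell$ is noncommutative. It contains $H$ and one root vector for each root $m\delta\pm\alpha_j$ with $j\in X$ and $m\ge1$, as well as $2n-1$ root vectors for each $m\delta$.
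\end{ex}

\begin{thebibliography}{ALPV26}

\bibitem[ALPV26]{ALPV26} A.~Appel, J.-R.~Li, T.~Prze\'zdziecki and B.~Vlaar, \emph{Quantum loop symmetric pairs and meromorphic abelian K-matrices}, arXiv:2611.17138.

\bibitem[AV22]{AV22} A.~Appel and B.~Vlaar, \emph{Universal K-matrices for quantum Kac--Moody algebras}, Represent. Theory \textbf{26} (2022).

\bibitem[BK19]{BK19} M.~Balagovi\'c and S.~Kolb, \emph{Universal K-matrix for quantum symmetric pairs}, J. reine angew. Math. \textbf{747} (2019).

\bibitem[BW18]{BW18} H.~Bao and W.~Wang, \emph{A new approach to Kazhdan--Lusztig theory of type B via quantum symmetric pairs}, Ast\'erisque \textbf{402} (2018).

\bibitem[BK20]{BK20} P.~Baseilhac and S.~Kolb, \emph{Braid group action and root vectors for the $q$-Onsager algebra}, Transform. Groups \textbf{25} (2020).

\bibitem[BKT14]{BKT14} P.~Baumann, J.~Kamnitzer and P.~Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014).

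\bibitem[Be94]{Be94} J.~Beck, \emph{Braid group action and quantum affine algebras}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem[Da93]{Da93} I.~Damiani, \emph{A basis of type Poincar\'e--Birkhoff--Witt for the quantum algebra of $\widehat{sl}(2)$}, J. Algebra \textbf{161} (1993).

\bibitem[DK19]{DK19} L.~Dobson and S.~Kolb, \emph{Factorisation of quasi K-matrices for quantum symmetric pairs}, Selecta Math. \textbf{25} (2019).

\bibitem[KT94]{KT94} S.~Khoroshkin and V.~Tolstoy, \emph{Twisting of quantum (super)algebras. Connection of Drinfeld's and Cartan--Weyl realizations for quantum affine algebras}, arXiv:hep-th/9404036.

\bibitem[Ko14]{Ko14} S.~Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. \textbf{267} (2014).

\bibitem[KY21]{KY21} S.~Kolb and M.~Yakimov, \emph{Defining relations of quantum symmetric pair coideal subalgebras}, Forum Math. Sigma \textbf{9} (2021).

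\bibitem[KY26]{KY26} S.~Kolb and M.~Yakimov, \emph{Short star products for quantum symmetric pairs and applications}, arXiv:2603.06132.

\bibitem[Le99]{Le99} G.~Letzter, \emph{Symmetric pairs for quantized enveloping algebras}, J. Algebra \textbf{220} (1999).

\bibitem[LP25]{LP25} J.-R.~Li and T.~Prze\'zdziecki, \emph{Boundary $q$-characters of evaluation modules for split quantum affine symmetric pairs}, preprint (2025).

\bibitem[LW21]{LW21} M.~Lu and W.~Wang, \emph{A Drinfeld type presentation of affine $\imath$quantum groups I: split ADE type}, Adv. Math. \textbf{393} (2021).

\bibitem[LWZ23]{LWZ23} M.~Lu, W.~Wang and W.~Zhang, \emph{Braid group action and quasi-split affine $\imath$quantum groups I}, Represent. Theory \textbf{27} (2023).

\bibitem[LWZ24]{LWZ24} M.~Lu, W.~Wang and W.~Zhang, \emph{Braid group action and quasi-split affine $\imath$quantum groups II: higher rank}, Comm. Math. Phys. \textbf{405} (2024).

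\bibitem[LYZ24]{LYZ24} M.~Lu, R.~Yang and W.~Zhang, \emph{PBW bases for $\imath$quantum groups}, preprint (2024).

\bibitem[Lu94]{Lu94} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, Boston, 1994.

\bibitem[Ne23]{Ne23} A.~Negu\c t, \emph{Shuffle algebras for quivers and $R$-matrices}, J. Inst. Math. Jussieu \textbf{22} (2023).

\bibitem[Pr23]{Pr23} T.~Prze\'zdziecki, \emph{Drinfeld rational fractions for affine Kac--Moody quantum symmetric pairs}, preprint (2023).

\bibitem[SV01]{SV01} B.~Sevenhant and M.~Van den Bergh, \emph{A relation between a conjecture of Kac and the structure of the Hall algebra}, J. Pure Appl. Algebra \textbf{160} (2001).

\bibitem[TW16]{TW16} P.~Tingley and B.~Webster, \emph{Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras}, Compos. Math. \textbf{152} (2016).

\bibitem[WZ23]{WZ23} W.~Wang and W.~Zhang, \emph{An intrinsic approach to relative braid group symmetries on $\imath$quantum groups}, Proc. Lond. Math. Soc. \textbf{127} (2023).

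\bibitem[Zh22a]{Zh22} W.~Zhang, \emph{A Drinfeld-type presentation of affine $\imath$quantum groups II: split BCFG type}, Lett. Math. Phys. \textbf{112} (2022).

\bibitem[Zh22b]{Zh22b} W.~Zhang, \emph{Relative braid group symmetries on $\imath$quantum groups of Kac--Moody type}, arXiv:2209.12860.

\end{thebibliography}

\end{document}
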